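\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}

\title{On homogeneous pairs in $3$-graphs and monotone subarrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We prove that for every fixed $r$, every $r$-colouring of the edges of the Cartesian product $K_N\square K_N$ contains a copy of $K_n\square K_n$ which is monochromatic in each direction, provided that $N\geq 2^{2^{C\log^3 n}}$. The previous bound was doubly exponential in $n$. It follows that every $3$-uniform hypergraph contains two sets $X,Y$, of size larger than any power of $\log\log N$, such that the triples of type $XXY$ are all edges or all non-edges, and the same holds for the triples of type $XYY$. We also prove that every $N\times N$ array with $N\geq 2^{Cn^{10}}$ has a monotone $n\times n$ subarray. This shows that the function in the two-dimensional Erd\H{o}s--Szekeres theorem of Fishburn and Graham is single exponential.
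\end{abstract}

\section{Introduction}

By a theorem of Erd\H{o}s and Rado \cite{ER}, every colouring of the triples of an $N$-set with a fixed number of colours has a monochromatic set of size $\Omega(\log\log N)$. For four or more colours, the stepping-up construction of Erd\H{o}s and Hajnal (see \cite{GRS}) shows that this is best possible. Much more can be said about special hypergraphs. Gishboliner and Tomon \cite{GT} proved that $3$-graphs in which no four vertices span exactly two edges have homogeneous sets of polynomial size. Their argument repeatedly finds a large pair of sets $(X,Y)$ on which both the triples of type $XXY$ and the triples of type $XYY$ are nearly homogeneous.

How large are the pairs of this kind that one can find in an \emph{arbitrary} colouring? If only the type $XXY$ is to be monochromatic, then Erd\H{o}s showed that sets of size $\Omega(\sqrt{\log N})$ exist, see \cite{CG}. The same size can be attained when one controls the triples which meet three different sets, by results of Conlon, Fox and Sudakov \cite{CFS1} and Mubayi \cite{Mubayi}. For the types $XXY$ and $XYY$ together, we know of no earlier bound better than $\Omega(\log\log N)$.

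It is natural to pose the question in bipartite form. Let $V_1,V_2$ be disjoint sets of size $N$, and call a triple \emph{mixed} if it meets both. Given a colouring of the mixed triples, we say that sets $X\subseteq V_1$ and $Y\subseteq V_2$ form a \emph{bi-homogeneous pair} if all triples of type $XXY$ have the same colour, and all triples of type $XYY$ have the same colour. Let $R_r(n)$ be the least $N$ such that every $r$-colouring has a bi-homogeneous pair with $|X|=|Y|=n$. The mixed triples correspond to the edges of $K_N\square K_N$, so $R_r(n)$ is the two-dimensional case of the multidimensional Ramsey number of Gir\~ao, Kronenberg and Scott \cite{GKS}. They proved a doubly exponential upper bound in every dimension, while a random colouring gives $R_r(n)\geq 2^{\Omega(n^2)}$. To our knowledge it was open whether $R_r(n)$ is doubly exponential, even for $r=2$. Our first result shows that it is not, for any number of colours.

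\begin{theorem}\label{thm:grid}
For every $r\geq 2$ there is $C=C(r)$ such that $R_r(n)\leq \exp(\exp(C\log^3 n))$ for all $n\geq 2$. In particular, every $r$-colouring of the triples of an $N$-set contains a bi-homogeneous pair of sets of size $\exp(\Omega((\log\log N)^{1/3}))$.
\end{theorem}

In this generality, each of the two types must be allowed its own colour. This follows from a routine application of stepping up.

\begin{claim}\label{claim:stepup}
For $n\geq 3$ there is a $4$-colouring of the triples of a set of size $2^{\lfloor 2^{n/2}\rfloor}$ with no disjoint $n$-sets $X,Y$ such that all triples in $X\cup Y$ meeting both $X$ and $Y$ have the same colour.
\end{claim}
\begin{proof}
Let $m=\lfloor 2^{n/2}\rfloor$, and let $\chi$ be a $2$-colouring of the pairs of $[m]$ with no monochromatic $n$-set \cite{Erdos}. Order $\{0,1\}^m$ lexicographically, and let $d(u,v)$ be the first coordinate in which $u$ and $v$ differ. Colour $u<v<w$ by $\chi(d(u,v),d(v,w))$ together with the sign of $d(v,w)-d(u,v)$. Suppose that $X,Y$ exist. By symmetry, we may assume that the common sign is positive. List $X\cup Y$ as $v_1<\dots<v_{2n}$, say with $v_{2n}\in X$. Let $v_s$ be the last element of $Y$, and put $d_i=d(v_i,v_{i+1})$. If $d_i>d_{i+1}$, then all triples $v_iv_{i+1}v_j$ with $j>i+1$ have negative sign, so $v_i,\dots,v_{2n}\in X$. Hence $d_1<\dots<d_s$. The triples $v_iv_jv_{s+1}$ now show that $\{d_i:v_i\in Y\}$ is monochromatic under $\chi$, a contradiction.
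\end{proof}

Our second result concerns the best-known special case of Theorem \ref{thm:grid}. A two-dimensional array of real numbers is \emph{monotone} if its rows are all increasing or all decreasing, and the same is true of its columns. Extending the Erd\H{o}s--Szekeres theorem \cite{ES}, Fishburn and Graham \cite{FG} proved in 1993 that there is a least $N=M(n)$ such that every $N\times N$ array of distinct reals has a monotone $n\times n$ subarray. They gave the lower bound $M(n)\geq n^{\Omega(n)}$. Buci\'c, Sudakov and Tran \cite{BST} improved the upper bound to $M(n)\leq 2^{2^{(2+o(1))n}}$, and asked whether the truth is closer to single or to double exponential. We answer this question.

\begin{theorem}\label{thm:ES}
$M(n)\leq 2^{O(n^{10})}$.
\end{theorem}

In the rest of this section we fix notation and sketch the arguments. Section \ref{sect:lemmas} contains a counting lemma and a regularization lemma, which are used in Section \ref{sect:grid} to prove Theorem \ref{thm:grid}. The proof of Theorem \ref{thm:ES}, in Section \ref{sect:ES}, is short and independent of the others, and may be read first.

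\subsection{Notation and preliminaries}

Logarithms are natural, $\log^+=\max(\log,0)$, and $\log^-=\max(-\log,0)$. We write $\KL(\mu\|\tau)=\E_\mu\log(\mu/\tau)$, which is nonnegative if $\mu$ and $\tau$ are probability measures. We assume throughout that $n$ is sufficiently large.

A \emph{system} $(\pi,h)$ consists of a finite set $I$ of \emph{parts}, a probability measure $\pi_a$ on a finite set for each $a\in I$, and a \emph{kernel} $h_e(v_a,v_b)\geq 0$ for each pair $e=ab$ of parts. We consider tuples $v=(v_a)_{a\in I}$. For $J\subseteq I$ we write $v_J=(v_a)_{a\in J}$ and $h_J=\prod_{e\subseteq J}h_e$. An expectation without a subscript is taken with independent $v_a\sim\pi_a$. The \emph{weight} of $v$ is $h_I(v)\prod_a\pi_a(v_a)$. The \emph{mass} of the system is the total weight $\E h_I$, and its \emph{law} is the probability measure proportional to the weight. A system $(\tau,w)$ on the same parts is an \emph{$(R,D)$-restriction} of $(\pi,h)$ if $\tau_a\leq e^D\pi_a$ for all $a$, $w_e\leq h_e$ for all $e$, and its mass is at least $e^{-R}$.

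A \emph{penalty} is a sum $\varphi=\sum_t\varphi_t$ over the triples $t$ of parts, where $\varphi_t\geq0$ depends only on $v_t$. Its \emph{value} in $(\pi,h)$ is $\langle\varphi\rangle=\sum_t\E[h_t\varphi_t]$.

\subsection{Outline of the proofs}

Suppose that $Y$ has been found, and that we try to build $X$ one vertex at a time. Each new vertex colours the elements of $Y$, and keeping a single colour class may halve $Y$. This is the source of the second exponential. We avoid the loss by giving each $y\in Y$ a supply of substitutes, which are themselves monochromatic with respect to the remaining candidates for $X$. If new vertices often give all the substitutes for $y$ the same unwanted colour, then the substitutes form one side of a bi-homogeneous pair. Otherwise, we replace each $y$ by a substitute of a better colour. The main task is then to replenish the supplies at a cost which does not multiply from step to step.

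For monotone arrays only consecutive elements of $Y$ interact, and two applications of Jensen's inequality replenish all the supplies. This step is of the same kind as the convexity arguments for blow-ups in \cite{KST,Mubayi}. For Theorem \ref{thm:grid} all elements of $Y$ interact. Here we describe the state by a system, so that it involves only constraints on pairs, and we record constraints on triples as events of tiny probability. If the kernels are spread in the sense of Kelley and Meka \cite{KM}, then parts can be duplicated freely. We restore spreadness by minimizing an entropy functional (Lemma \ref{lem:main}), and schedule these restorations like a binary counter, as in \cite{BS}. The combinatorial part of the argument is phrased as a game, in which a test of triples adapts the embedding argument of \cite{CFS2}.

\section{The Main Lemmas}\label{sect:lemmas}

In this section, $k$ is a large even integer, $P$ is a power of $k$ with $k^{20}\leq P\leq e^k$, and
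$$\varepsilon=P^{-2},\qquad \delta=k^{-4},\qquad \zeta=e^{-P^3}.$$
All systems have between $2$ and $k$ parts, and $S$ always denotes a number with $P^{10}\leq S\leq e^P$. A kernel $g$ on a pair $ab$ is \emph{$S$-spread} if $g\leq e^{P^2}$, its average over either variable is identically $1$ on the support of the other, and for all sets $U,U'$,
$$\E[g\one_{U\times U'}]\leq(1+\varepsilon)\pi_a(U)\pi_b(U')+e^{-S}.$$
A system $(\pi,h)$ is \emph{$S$-regular} if $h_e\leq e^P$ for every $e$, and there are $S$-spread kernels $g_e\geq h_e$ with $\E[g_e-h_e]\leq k^{-6}$.

\begin{lemma}\label{lem:delete}
Let $g$ be an $S$-spread kernel on $ab$. Let $f$ be a product of nonnegative functions of independent variables, none of which depends on both $v_a$ and $v_b$. Then $\E[fg]\leq(1+\varepsilon)\E f+e^{-S}\max f$.
\end{lemma}
\begin{proof}
Once the other variables are fixed, $f$ is a function of $v_a$ times a function of $v_b$. Splitting both into level sets writes $f$ as a nonnegative combination of indicators of rectangles, with coefficients summing to at most $\max f$.
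\end{proof}

We refer to this step as \emph{deleting the edge} $ab$. It also applies to any kernel bounded by a spread one. Deleting at most $k^2$ edges from a product bounded by $e^{P^4}$ costs a factor $1+\delta$ and an additive term $\zeta$.

The next lemma is a sparse counting lemma of the type proved by Kelley, Lovett and Meka \cite{KLM} and by Filmus, Hatami, Hosseini and Kelman \cite{FHHK}. We use their positivity and decoupling arguments, and give a proof because we need polynomial dependence on $k$.

\begin{lemma}\label{lem:count}
Let all the kernels $g_e$ be $S$-spread, let $J\subseteq I$, and let $0\leq f(v_J)\leq e^{P^3}$. Then
$$\Big|\E\Big[f\prod_{e\not\subseteq J}g_e\Big]-\E f\Big|\leq\delta\,\E f+\zeta.$$
\end{lemma}
\begin{proof}
Put $p=P^4$ and $q=P^6$. For a spread kernel $g(x,y)$, let
$$\Gamma(y,y')=\E_x(g(x,y)-1)(g(x,y')-1)=\E_xg(x,y)g(x,y')-1.$$
Every moment of $\Gamma$ is nonnegative, as $\E\Gamma^j=\E_{x_1,\dots,x_j}\big(\E_y\prod_l(g(x_l,y)-1)\big)^2$. Deleting the $2q$ edges of $K_{2,q}$ gives $\E(1+\Gamma)^q\leq 2(1+\varepsilon)^{2q}\leq2e^{2p}$. Hence $\binom qp\E\Gamma^p\leq 2e^{2p}$, and so $\E\Gamma^p\leq2(e^2\varepsilon)^p$.

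Now consider a star with centre $x$, leaves $y_1,\dots,y_d$ and spread kernels $g_1,\dots,g_d$, where $d\leq k$. Let $F=\E_x\prod_jg_j(x,y_j)$. Then $F-1=\sum_jF_j$, where
$$F_j=\E_x[(g_j(x,y_j)-1)B_j(x)],\qquad B_j(x)=\prod_{i<j}g_i(x,y_i).$$
Expand the $p$-th power and apply the Cauchy--Schwarz inequality in $x_1,\dots,x_p$. With $\Gamma_j$ defined from $g_j$ as above, we get
$$\E F_j^p\leq(\E\Gamma_j^p)^{1/2}\Big(\E_{x_1,\dots,x_p}\Big(\E_{y_1,\dots,y_{j-1}}\prod_lB_j(x_l)\Big)^2\Big)^{1/2}\leq\big(2(e^2\varepsilon)^p\cdot2^{p+1}\big)^{1/2}\leq(4/P)^p,$$
where we deleted at most $2kp$ edges to bound the second factor. So $\|F-1\|_p\leq4k/P$, and $|F-1|\leq12k/P$ outside a set of measure $e^{-P^4}$. Integrate out the parts in $I\setminus J$ one at a time. Each of them contributes a factor $1\pm12k/P$ and an additive error of at most $e^{3P^3-P^4}$.
\end{proof}

In a regular system, call a value $v_a$ \emph{good} if $\sum_{b\neq a}\E_{v_b}[g_{ab}-h_{ab}]\leq k^{-3}$. By Markov's inequality, the values of $v_a$ which are not good have measure at most $k^{-2}$.

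\begin{lemma}\label{lem:extend}
Let $(\pi,h)$ be $S$-regular and let $J\subseteq I$. Suppose that $0\leq f(v_J)\leq e^{P^3}$, and that $f$ vanishes unless all $v_a$, $a\in J$, are good. Then $\E[f\prod_{e\not\subseteq J}h_e]\geq(1-1/k)\E f-k^3\zeta$.
\end{lemma}
\begin{proof}
Replacing $g$ by $h$ in Lemma \ref{lem:count} loses at most the sum over $e\not\subseteq J$ of $\E[f(g_e-h_e)\prod g_{e'}]$, where the product is over the other pairs $e'\not\subseteq J$. Delete these other pairs. The terms with $e$ meeting $J$ then sum to at most $2k^{-2}\E f$, and the remaining terms sum to at most $2k^{-4}\E f$, up to a total error of $k^2\zeta$.
\end{proof}

A sum of functions of pairs may be small only because large terms cancel. The following lemma removes such cancellation, using an approximate Hoeffding decomposition.

\begin{lemma}\label{lem:cancel}
Let all the kernels $g_e$ be $S$-spread, and write $\nu(f)=\E[g_If]$. Let $\xi=\sum_e\xi_e(v_e)$, where $|\xi_e|\leq e^{5P}$, $\sum_e\E[g_e\xi_e]\leq2k^2$ and $\nu(\max(-\xi,0))\leq1$. Then $\xi=\sum_e\xi'_e(v_e)$ for some functions with $\sum_e\E[g_e|\xi'_e|]\leq13k^4$.
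\end{lemma}
\begin{proof}
For $|J|\leq2$ and a function $f(v_e)$, define $E_Jf$ to be $f$ if $J=e$, and otherwise the average of $g_ef$ over the variables in $e\setminus J$. Then $\E[g_JE_Jf]=\E[g_ef]$.

Let $0\leq f\leq e^{P^2}$ and $0\leq u(v_J)\leq1$. Deleting all edges other than $e$ and $J$ gives $\nu(uf)\leq(1+\delta)\E[g_JuE_Jf]+\zeta$. Apply this to $u$ and to $1-u$, and use $\nu(f)\geq(1-\delta)\E[g_ef]-\zeta$ from Lemma \ref{lem:count}. We get
$$|\nu(uf)-\E[g_JuE_Jf]|\leq2\delta\,\E[g_ef]+2\zeta.$$
Put $\Xi_J=\sum_eE_J\xi_e$ and $M=\sum_e\E[g_e|\xi_e|]$. Splitting into positive and negative parts, we see that as long as all $|\xi_e|\leq e^{P^2}$,
\begin{equation}\label{eq:pseudo}
|\nu(u\xi)-\E[g_Ju\,\Xi_J]|\leq4\delta M+1\qquad\text{whenever }|u(v_J)|\leq1.
\end{equation}
The case $J=\emptyset$ gives $\nu(|\xi|)\leq2k^2+3+4\delta M$. Taking $u$ to be the sign of $\Xi_J$ then gives $\E[g_J|\Xi_J|]\leq3k^2+8\delta M$ for every $J$.

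With $s=|I|$, we have the identity
$$\xi=\sum_{|J|=2}\Xi_J-(s-2)\sum_{|J|=1}\Xi_J+\binom{s-1}2\Xi_\emptyset,$$
as one checks for each $\xi_e$ separately. Assigning each term to a pair which contains $J$, we obtain a new representation of $\xi$. It has the same value of $\sum_e\E[g_e\xi_e]$, and $\max|\xi_e|$ grows by a factor of at most $k^4$. The quantity $M$ is replaced by at most $2k^2(3k^2+8\delta M)\leq6k^4+M/2$. Repeat this $8P$ times. All functions stay bounded by $e^{P^2}$, and at the end $M\leq13k^4$.
\end{proof}

We now come to the main lemma. It makes a restriction regular again, and the point is that the increase in the penalty does not depend on $R$ or $S$. In the proof we choose a law which minimizes a suitable entropy. Minimality forces its marginals on pairs to be spread. We then use Lemma \ref{lem:cancel} to compare the law with the product of these marginals.

\begin{lemma}\label{lem:main}
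Let $k^2\leq R\leq P/k^{13}$ and $S'\geq3(D+SP^5)$. Let $(\pi,h)$ be an $S'$-regular system with $h_e\leq e^{P-k^{13}R}$, and let $(\tau,w)$ be an $(R,D)$-restriction of it. Let $\varphi\leq e^P$ be a penalty whose expectation under the law of $(\tau,w)$ is at most $1$. Then there is an $S$-regular system $(\pi',h')$ such that
\begin{enumerate}
\item $\pi'_a\leq e^{D+SP^5}\pi_a$ and $h'_e\leq e^{k^{13}R}h_e$ for all $a$ and $e$;
\item every tuple of positive weight in $(\pi',h')$ has positive weight in $(\tau,w)$;
\item $\langle\varphi\rangle\leq e^{k^{20}}$ in $(\pi',h')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\theta=\varepsilon/4$ and $\sigma=\theta/(kS)$. Consider kernels $u_e$ with values in $[0,1]$ which vanish wherever $w_e$ does, and for which $(\tau,(h_eu_e))$ has mass $Z>0$. Let $\mu$ be the law of this system, let $\mu_a$ and $\mu_e$ be its marginals, and define
$$\psi=\log\frac{\mu}{h_I\prod_a\mu_a}+\sigma\sum_a\log^+\frac{\mu_a}{\tau_a}+\theta\sum_e\log\frac1{u_e}+\varphi,\qquad\Phi=\E_\mu\psi.$$

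For $u_e=w_e/h_e$ we have $\Phi\leq R+3$. Indeed, replacing each $\mu_a$ by $\tau_a$ can only increase the expectation of the first term, and makes that term at most $R$. Each of the other three terms has expectation at most $1$. For the second this holds because $\mu\leq e^{P^2}\prod_a\tau_a$, and for the third because $\E_\mu\prod_eu_e^{-1}\leq e^{P^2}$.

The first term always has expectation at least $-k^2P/2$, and the others are nonnegative. So if $\Phi\leq R+3$, then each of the last three terms has expectation at most $P^2$. In particular,
\begin{equation}\label{eq:crude}
\E_\mu\varphi\leq P^2,\qquad|\log Z|\leq R+3+P^2/\sigma+P^2/\theta\leq e^{2P}.
\end{equation}
Hence $\Phi$ attains its minimum. Fix a minimizer, and put $\pi'_a=\mu_a$ and $g_e=\mu_e/(\mu_a\mu_b)$ for $e=ab$. In the rest of the proof, $\E$ refers to $\pi'$.

\begin{claim}
Each $g_e$ is $S$-spread, and $\mu_a\leq e^{SP^5}\tau_a$ for each $a$.
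\end{claim}
\begin{proof}
Multiply $u_e$ by a function $f(v_e)\in[0,1]$ with $m=\E_\mu f>0$. The new law is $\mu'=f\mu/m$, and $\mu'_c\leq\mu_c/m$ for every part $c$. By minimality,
\begin{equation}\label{eq:var}
\Phi\leq\E_{\mu'}\psi+(1-\theta)\E_{\mu'}\log f+(1+\sigma k)\log\frac1m-\sum_c\KL(\mu'_c\|\mu_c).
\end{equation}
Let $y$ be in the support of $\mu_e$, take $f=1-s\one_{\{v_e=y\}}$, and let $s\to0$. The terms of first order in $s$ give
\begin{equation}\label{eq:first}
\E_\mu[\psi\mid v_e=y]\leq\Phi+\theta+\sigma k\leq\Phi+2\theta.
\end{equation}
Next take $f=\one_{U\times U'}$. Then $\E_{\mu'}\psi\leq\Phi+2\theta$ by \eqref{eq:first}. Also $\KL(\mu'_a\|\mu_a)\geq\log(1/\mu_a(U))$, and similarly for $b$. If $m\geq e^{-S}$, then \eqref{eq:var} gives
$$m\leq e^{3\theta}\mu_a(U)\mu_b(U')\leq(1+\varepsilon)\mu_a(U)\mu_b(U').$$
This is the required bound on rectangles.

Finally, the conditional expectation of $\log(\mu/\prod_c\mu_c)$ given $v_e=y$ is at least $\log g_e(y)$. So \eqref{eq:first} implies that $\log g_e(y)+\sigma\log^+(\mu_a/\tau_a)(y_a)\leq P^2$. Thus $g_e\leq e^{P^2}$. The averages of $g_e$ equal $1$ by definition, so every $y_a$ in the support of $\mu_a$ lies in a pair $y$ with $g_e(y)\geq1$. Hence $\log(\mu_a/\tau_a)\leq P^2/\sigma\leq SP^5$.
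\end{proof}

Since $\pi'_a\leq e^{S'/3}\pi_a$ and $(\pi,h)$ is $S'$-regular, we have $\E h_e\leq2$, and therefore $\E[g_e\log^-(g_e/h_e)]\leq2$. Let $\nu$ be the weight function of $(\pi',g)$, and let $\ell=\log(\nu/\mu)$. This is finite wherever $\nu>0$. The total weight of $\nu$ is at most $2$, so $\E_\mu\ell\leq1$. It follows that $\sum_e\E[g_e\log(g_e/h_e)]\leq\Phi+1$, and so
\begin{equation}\label{eq:relative}
\sum_e\E[g_e\log^+(g_e/h_e)]\leq3R.
\end{equation}

\begin{claim}
There are sets $\mathcal A_e$ with $\mu_e(\mathcal A_e)\geq1-2k^{-12}$ such that $\nu(v)\leq e^{k^{19}}\mu(v)$ whenever $v_e\in\mathcal A_e$ for all $e$.
\end{claim}
\begin{proof}
With $c=\log(1/Z)$, we have
$$\ell=\sum_e\Big(\log\frac{g_e}{h_e}+\log\frac1{u_e}\Big)+\sum_a\log\frac{\mu_a}{\tau_a}-c.$$
Replace each logarithm by $\log^+$, and assign each vertex term to a pair containing that vertex. This gives functions $\ell_e(v_e)\geq0$ with $\ell\leq\sum_e\ell_e-c$. Since $\E_\mu\log^-(\mu_a/\tau_a)\leq1$, they satisfy $\sum_e\E[g_e\ell_e]-c\leq2k^2$.

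Let $\xi=\sum_e\min(\ell_e,e^{4P})-c$. If no term is truncated then $\xi\geq\ell$, and otherwise $\xi\geq0$ by \eqref{eq:crude}. Hence $\max(-\xi,0)\leq e^{-\ell}=\mu/\nu$. So Lemma \ref{lem:cancel} applies, and gives a representation $\xi=\sum_e\xi'_e$. Let $\mathcal A_e$ be the set where $\ell_e\leq e^{4P}$ and $|\xi'_e|\leq13k^{16}$. It has the required measure by Markov's inequality and \eqref{eq:crude}. On the tuples in question, $\ell\leq\xi\leq k^{19}$.
\end{proof}

Let $h^0_e$ equal $g_e$ on the pairs in $\mathcal A_e$ with $g_e\leq e^{k^{13}R}h_e$, and $0$ elsewhere. By \eqref{eq:relative}, $\E[g_e-h^0_e]\leq3k^{-12}$. So $(\pi',h^0)$ is $S$-regular, and in each part the values which are not good have measure at most $3k^{-8}$. Obtain $h'_e$ from $h^0_e$ by setting it to $0$ on all pairs containing such a value. Then $(\pi',h')$ is $S$-regular and satisfies Items 1 and 2. Applying Lemma \ref{lem:extend} to $h^0$ and each function $h'_t\varphi_t$, we get
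$$\langle\varphi\rangle\leq2\,\E[h^0_I\varphi]+1\leq2e^{k^{19}}\E_\mu\varphi+1\leq e^{k^{20}}.$$
This proves Item 3.
\end{proof}

\section{Proof of Theorem \ref{thm:grid}}\label{sect:grid}

Fix a colouring of the mixed triples of $V_1\cup V_2$ with the colours $1,\dots,r$, and suppose that it has no bi-homogeneous pair of $n$-sets. A triple with a repeated vertex has no colour.

We begin by describing a game between Builder and Painter. A \emph{position} consists of parts, marks and records.
\begin{itemize}
\item Each part belongs to one of the two sides. It stands for a vertex on that side which has not yet been chosen.
\item A \emph{mark} consists of a mixed triple of parts, a colour, and a positive integer called its \emph{rank}. It says that the triple is very unlikely to have that colour.
\item A \emph{record} $(Y,z,c,c',W)$ consists of a set $Y$ of $n$ parts on one side, a part $z$ on the other side, colours $c,c'$, and a set $W$ of actual vertices on the side of $z$. All records with $W=\emptyset$ are always present.
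\end{itemize}
A tuple $v$ \emph{respects} the record $(Y,z,c,c',W)$ if $v_z\notin W$ and, for all distinct $y,y'\in Y$, the following hold. The triple $\{v_y,w,w'\}$ has colour $c$ for all distinct $w,w'\in W\cup\{v_z\}$, and the triple $\{w,v_y,v_{y'}\}$ has colour $c'$ for all $w\in W$.

The game starts with one part on each side and no marks. Builder has two kinds of move.

\medskip
\noindent\textbf{Split.} A part is replaced by two copies, each of which inherits all of its marks and records. Triples containing both copies have no marks.

\medskip
\noindent\textbf{Test.} Builder chooses two records $(Y,x,c,c',W)$ and $(Y,x',c,c',W)$ with $x\neq x'$. He also chooses a number $p$ larger than the rank of every mark inside $J=Y\cup\{x,x'\}$. Painter gives one of the following answers.
\begin{enumerate}
\item[(a)] She marks $c$ on a triple $\{y,x,x'\}$ with $y\in Y$, and deletes the other parts of $J$.
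\item[(b)] She marks $c'$ on a triple $\{x',y,y'\}$ with $y,y'\in Y$, and deletes the other parts of $J$.
\item[(c)] She deletes $x'$, and adds a record $(Y,x,c,c',W\cup\{w\})$ with $w\notin W$.
\end{enumerate}
A new mark has rank $p$, which we also call the rank of the test. Marks and records involving deleted parts disappear. Builder \emph{wins} if some triple has all $r$ colours marked, or some record has $|W|=n$. The \emph{descendants} of a part are the part itself and all parts obtained from it by splits.

We show first that Builder can win quickly, and then that Painter can survive for a long time if $N$ is large.

\begin{lemma}\label{lem:strategy}
Let $0\leq j\leq r$, let $z$ be a part, and let $A$ be a set of $s\geq1$ parts on the other side. In $(sn)^{O_r(1)}$ moves, with tests of rank at most $jr$, Builder can either win or obtain the following: distinct descendants $x,x'$ of $z$, and a descendant $a'$ of each $a\in A$, such that the colours $1,\dots,j$ are marked on every triple $\{a',x,x'\}$.

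Only descendants of $z$ and of the parts in $A$ are split or deleted. Marks are added only to triples which contain two descendants of $z$ or two descendants of a single part in $A$.
\end{lemma}
\begin{proof}
For $j=0$, split $z$. Suppose that the lemma holds for $j$; we prove it for $j+1$. Builder keeps a current descendant of $z$, which we continue to call $z$. For each $a\in A$, he keeps the following descendants of $a$.
\begin{itemize}
\item An \emph{active set} $Y$ of $n$ parts, with a \emph{level} $0\leq i<r$ and a record $(Y,z,j+1,i+1,W)$. For distinct $y,y'\in Y$, the colours $1,\dots,i$ are marked on $\{z,y,y'\}$, and all marks on this triple have rank at most $jr+i$.
\item Lists $L_1,\dots,L_{r-1}$, each with fewer than $n-1$ parts, where $L_1,\dots,L_i$ are empty. Suppose that $y\in L_l$, and that $y'$ comes later in $L_l$, or lies in a list of smaller index, or lies in $Y$. Then the colours $1,\dots,l$ are marked on $\{z,y,y'\}$, and all marks on this triple have rank at most $jr+l$.
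\end{itemize}
At the start he splits each $a$ into $n$ parts. These form an active set of level $0$ with $W=\emptyset$, and the lists are empty.

Builder now makes a sequence of \emph{attempts}. He begins an attempt by applying the induction hypothesis to $z$ and to the set of all parts in the active sets and lists, and replaces each of these parts by the descendant obtained. The properties above now hold with either $x$ or $x'$ in place of $z$. Moreover, the colours $1,\dots,j$ are marked on $\{y,x,x'\}$ for every active $y$, and all marks on this triple have rank at most $jr$.

Next he goes through the parts $a\in A$ in turn. He splits each element of the active set $Y$ of $a$ once, so as to obtain a copy $Y^*$ of $Y$. He then tests the records $(Y^*,x,j+1,i+1,W)$ and $(Y^*,x',j+1,i+1,W)$ with rank $jr+i+1\leq(j+1)r$. This move is legal by the bounds on the ranks.

If the answer is (a), then he takes $a'$ to be the surviving element of $Y^*$, and moves on to the next part of $A$. Note that $Y$ is still intact. If all answers in the attempt are (a), then he is done.

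If the answer is (c), then he makes $Y^*$ the active set of $a$, with the new record. He puts $z=x$ and starts a new attempt.

If the answer is (b), then the colours $1,\dots,i+1$ are marked on $\{x',y,y'\}$. If $i+1=r$, he has won. Otherwise he puts $z=x'$ and appends $y$ to $L_{i+1}$. If now $|L_{i+1}|=n-1$, then $L_{i+1}\cup\{y'\}$ becomes the active set, with level $i+1$, and $L_{i+1}$ is emptied. If not, he splits $y'$ into $n$ parts, which become the active set, with level $0$. In both cases he resets $W$ to $\emptyset$ and starts a new attempt.

In each case the listed properties are preserved. Parts which are no longer used are ignored, and the data kept for the other elements of $A$ is unaffected.

It remains to count the moves. For a fixed $a$, consider the vector $(|L_{r-1}|,\dots,|L_1|)$, where we count $|L_i|$ as $n-1$ while the active set has level $i\geq1$. Each answer (b) increases this vector lexicographically, so $a$ receives at most $n^r$ such answers. Before the first of them, and between two consecutive ones, $a$ receives fewer than $n$ answers (c), unless Builder wins. So there are $O(sn^{r+1})$ attempts. Each consists of one application of the induction hypothesis with at most $srn$ parts, and $O(sn)$ further moves.
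\end{proof}

Taking $j=r$ and $s=1$, we see that Builder can win within $2^L$ moves, for some $L=\Theta_r(\log n)$, with tests of rank at most $r^2$. If he wins earlier, he continues with arbitrary splits. Set $k=2^L+2$, so that no position has more than $k$ parts. Define
$$\lambda_p=k^{20+5(r^2+1-p)}\quad(1\leq p\leq r^2+1),\qquad R_l=k^{16l+3}\lambda_1,\qquad P=R_{L+1},\qquad S_l=P^{10+6l}.$$
Then $\log P=O_r(\log^2n)$ and $\log S_L=O_r(\log^3n)$. In particular, Section \ref{sect:lemmas} applies with these parameters.

For a position and a number $0\leq\alpha\leq k^4$, called the \emph{age}, define the penalty
$$\varphi^\alpha(v)=\sum_{\text{marks }(t,c,p)}e^{\lambda_p-\alpha\lambda_{p+1}}\,\one[v_t\text{ has colour }c].$$
Each coefficient lies between $e^{\lambda_p/2}$ and $e^{\lambda_p}$, so $\varphi^\alpha\leq e^P$. Increasing the age by $1$ divides the penalty by at least $e^{k^{20}}$.

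Consider a system on the parts of the position, with each $\pi_a$ supported on the side of $a$, in which every tuple of positive weight respects all records. We say that it \emph{models} the position at age $\alpha$ if $\varphi^\alpha$ has expectation at most $1$ under its law. We say that it \emph{locally models} the position at age $\alpha$ if $\langle\varphi^\alpha\rangle\leq1$.

A system for one position can be \emph{pulled back} to any later position. Each part gets the measure of its ancestor, and each pair gets the kernel of its ancestors, or the constant kernel $1$ if the two ancestors coincide. This operation preserves $S$-regularity.

\begin{lemma}\label{lem:move}
Suppose that an $S_0$-regular system $(\pi,h)$ locally models a position at age $\alpha$. Then Painter can answer Builder's next move so that the new position is modelled, at age $\alpha+k^2+1$, by an $(R_0,S_0/10)$-restriction of the pull-back of $(\pi,h)$.
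\end{lemma}
\begin{proof}
For a split, use the pull-back itself. Its mass is at least $1/2$ by Lemma \ref{lem:extend}, and the value of the penalty at most doubles. Deleting edges shows that the expectation of $\varphi^\alpha$ under its law is at most $5$, which is absorbed by the increase in age.

Now consider a test of rank $p$ on the set $J$, and write $\varphi=\varphi^\alpha$. For a triple $t\not\subseteq J$, let $\bar\varphi_t(v_{t\cap J})$ be the average of $\varphi_t\prod_{e\subseteq t,\,e\not\subseteq J}h_e$ over the variables in $t\setminus J$. Let $F_0(v_J)$ be the indicator of the event that all $v_a$, $a\in J$, are good and that $\bar\varphi_t\leq k$ for all $t\not\subseteq J$. It is a product of functions of at most two variables each. We have $\E h_J\geq1-2/k$ by Lemma \ref{lem:extend}, and $\sum_t\E[h_{t\cap J}\bar\varphi_t]\leq1$. Markov's inequality and deletion of edges therefore give $\E[F_0h_J]\geq1/2$.

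List the requirements that each $\{y,x,x'\}$ has colour $c$, and that each $\{x',y,y'\}$ has colour $c'$, as $(t_1,c_1),\dots,(t_s,c_s)$. Here $s\leq k^2/2$. Put
$$F_m=F_{m-1}\one[v_{t_m}\text{ has colour }c_m],\qquad\eta=e^{-\lambda_p}.$$
Suppose first that $\E[F_mh_J]<\eta\,\E[F_{m-1}h_J]$ for some $m$, and take the least such $m$. Then Painter marks $c_m$ on $t_m$, and we set $F=F_{m-1}$ and $K=J\setminus t_m$. If there is no such $m$, then she will answer (c), and we set $F=F_s$ and $K=\{x'\}$. In both cases $K$ is the set of deleted parts, and $\E[Fh_J]\geq\eta^s/2$. By Lemma \ref{lem:extend},
$$Z:=\E[Fh_I]\geq\tfrac12\E[Fh_J]\geq e^{-k^2\lambda_p}.$$

Let $\mu$ be the probability measure proportional to $Fh_I\prod_a\pi_a$. We bound the terms of the penalty under $\mu$ by deleting edges.
\begin{itemize}
\item If $t\not\subseteq J$, delete the edges which lie in neither $t$ nor $J$. This gives $\E[Fh_I\varphi_t]\leq2\E[Fh_J\bar\varphi_t]+\zeta$, and so $\E_\mu\varphi_t\leq5k$.
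\item The triples $t\subseteq J$ contribute at most $3/Z\leq3e^{k^2\lambda_p}$ in total. All their old marks have rank less than $p$, so increasing the age by $k^2$ divides this contribution by at least $e^{k^2\lambda_p}$.
\item If there is a new mark, then its event has $\mu$-probability at most $5\eta$, and its coefficient is at most $1/\eta$.
\end{itemize}
Hence the penalty $\varphi'$ of the new position at age $\alpha+k^2$ satisfies $\E_\mu\varphi'\leq2k^4$.

We now condition on a value $\rho$ of $v_K$. For $b\notin K$, let $G_b(v_b)=\prod_{a\in K}h_{ab}(\rho_a,v_b)$, and let
$$Z(\rho)=\E\Big[F(\rho,\cdot)\,h_{I\setminus K}\prod_{b\notin K}G_b\Big].$$
The values $\rho$ with $Z(\rho)<Z/10$ have $\mu$-probability at most $\E h_K/10\leq1/5$. Those with $\E_\mu[\varphi'\mid\rho]>20k^4$ have $\mu$-probability at most $1/10$. By Lemma \ref{lem:count} for the parts $K\cup\{b\}$, the values with $\E G_b>2$ have $\pi$-measure at most $2\zeta$, and so they have $\mu$-probability at most $e^{-P}$. Fix $\rho$ in the support of $\mu$ and outside all of these sets.

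By the choice of $K$, the function $F(\rho,\cdot)$ is a product of $[0,1]$-valued functions of at most two variables each. Put $\tau_b=\pi_b(1+G_b)/(1+\E G_b)$. Absorb the factors of $F(\rho,\cdot)$ and the factors $G_b/(1+G_b)$ into the kernels $h_e$, $e\subseteq I\setminus K$. The resulting system has law $\mu(\cdot\mid\rho)$ and mass at least $3^{-k}Z/10\geq e^{-R_0}$. Also $\tau_b\leq(1+e^{kP})\pi_b$. So it is a restriction of the required kind, and one more unit of age brings the expected penalty below $1$.

The old records are still respected. In the case of answer (c), Painter takes $w=\rho_{x'}$. The new record is then respected because of the two tested records and the requirements included in $F_s$.
\end{proof}

Applying Lemma \ref{lem:main} to the same reference system after every move would lose a factor of $k^{O(1)}$ in the exponent each time. The next lemma loses this factor only $L$ times, by playing each half of a block of moves relative to its own reference system.

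\begin{lemma}\label{lem:block}
Let $0\leq l\leq L$. Suppose that an $S_l$-regular system $(\pi,h)$ with $h_e\leq e^{P-R_l}$ locally models a position at age $\alpha$. Then Painter can answer Builder's next $2^l$ moves so that the resulting position is modelled, at age $\alpha+(2^{l+1}-1)(k^2+1)$, by an $(R_l,S_l/10)$-restriction of the pull-back of $(\pi,h)$.
\end{lemma}
\begin{proof}
The case $l=0$ is Lemma \ref{lem:move}. Let $l\geq1$ and put $R=R_{l-1}$. Use the induction hypothesis for the first $2^{l-1}$ moves. Apply Lemma \ref{lem:main} to the resulting restriction, with $S=S_{l-1}$ and $S'=S_l$. We obtain an $S_{l-1}$-regular system $(\pi',h')$ which locally models the current position after one more unit of age. Writing $h$ also for its pull-backs, we have
$$h'_e\leq e^{k^{13}R}h_e\leq e^{P-R}.$$
So we can apply the induction hypothesis to $(\pi',h')$ for the remaining $2^{l-1}$ moves. Let $(\tau,w)$ be the resulting system.

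Divide each $w_e$ by $e^{k^{13}R}$. This does not change the law, and now $w_e\leq h_e$. The mass is at least $e^{-R-k^{15}R}\geq e^{-R_l}$. Finally, $\log(\tau_a/\pi_a)\leq2S_{l-1}/10+S_{l-1}P^5\leq S_l/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grid}]
Suppose that $N\geq e^{S_L}$ and that the colouring has no bi-homogeneous pair of $n$-sets. The initial position is locally modelled at age $0$ by the uniform measures on $V_1$ and $V_2$ with the constant kernel $1$. Let Builder follow Lemma \ref{lem:strategy}, and let Painter follow Lemma \ref{lem:block} with $l=L$. All ages stay below $k^4$. The final position is won for Builder, and is modelled by a system with law $\mu$.

If some record has $|W|=n$, then for any $v$ in the support of $\mu$, the sets $W$ and $\{v_y:y\in Y\}$ form a bi-homogeneous pair of $n$-sets. This is a contradiction.

So some triple $t$ has all its colours marked. Under $\mu$, each colour appears on $v_t$ with probability at most $e^{-k^{20}}$. Hence $v_t$ has a repeated vertex with probability at least $1/2$. However, our system is an $(R_L,S_L/10)$-restriction of the uniform one, so this probability is at most $e^{R_L+S_L/10}/N<1/2$. This contradiction shows that $R_r(n)\leq\lceil e^{S_L}\rceil=\exp(\exp(O_r(\log^3n)))$.

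For the second statement of the theorem, divide the ground set into two halves.
\end{proof}

\section{Proof of Theorem \ref{thm:ES}}\label{sect:ES}

Let $f(x,y)$, $x,y\in[N]$, be an array of distinct reals with rows $x$ and columns $y$. Suppose that it has no monotone $n\times n$ subarray. Put $t=n^2$ and $K=2^{3n^4}$. We start with the lemma which provides the substitutes.

\begin{lemma}\label{lem:substitute}
Let $Y_1,\dots,Y_n$ be sets of $t$ columns each, and let $U$ be a set of at least $K$ rows. Then there are $x\in U$, a set $U'\subseteq U$ with $|U'|\geq|U|/K$, and columns $y_i\in Y_i$, such that $x<x'$ and $f(x,y_i)<f(x',y_i)$ for all $x'\in U'$ and $i\in[n]$.
\end{lemma}
\begin{proof}
Choose $U_0\subseteq U$, with $|U_0|\geq|U|/(t!)^n$, so that for each $i$ all rows in $U_0$ order their entries in $Y_i$ in the same way. By the Erd\H{o}s--Szekeres theorem, each $Y_i$ contains an $n$-set $Y'_i$ on which these rows are all increasing or all decreasing.

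For $l=1,\dots,n^2$, let $x_l$ be the first row in $U_{l-1}$. Let $U_l$ be a largest subset of $U_{l-1}\setminus\{x_l\}$ such that, for every $y\in\bigcup_iY'_i$, the sign of $f(x',y)-f(x_l,y)$ is the same for all $x'\in U_l$. Each step loses a factor of at most $2^{n^2+1}$, so $|U_l|\geq|U|/K$ throughout.

Say that step $l$ is \emph{bad for $i$} if this sign is negative for all $y\in Y'_i$. If $n$ steps were bad for the same $i$, then their rows $x_l$ and the columns $Y'_i$ would form a monotone subarray. So some step $l$ is bad for no $i$, and we take $x=x_l$ and $U'=U_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ES}]
Assume that $N\geq2^{Cn^{10}}$ for a sufficiently large constant $C$. Consider tuples consisting of rows $x_1,\dots,x_n$ and \emph{blocks} $Y_1,\dots,Y_n\in[N]^t$ of columns, with repetitions allowed. For $0\leq j\leq n-1$, call such a tuple a \emph{$j$-scheme} if the following hold.
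\begin{enumerate}
\item If $y$ is an entry of $Y_i$ and $y'$ is an entry of $Y_{i+1}$, then $y<y'$ and $f(x_l,y)<f(x_l,y')$ for all $l\in[n]$.
\item If $l\leq j$ and $l<l'$, then $x_l<x_{l'}$ and $f(x_l,y)<f(x_{l'},y)$ for every entry $y$ of every block.
\end{enumerate}
Let $p_j$ be the proportion of all tuples which are $j$-schemes. An $(n-1)$-scheme gives a monotone $n\times n$ subarray, by taking one entry from each block. So it suffices to show that $p_{n-1}>0$.

The key observation is that the conditions never relate two entries of odd blocks, or two entries of even blocks. Thus, in a uniformly random $j$-scheme, the entries of the odd blocks are independent once we fix the rows and the even blocks, and the entries of any one block are identically distributed. The same holds with odd and even exchanged.

We first bound $p_0$. In every row, any $n^2$ columns contain $n$ columns on which the row is monotone. By averaging, and replacing $f$ by $-f$ if necessary, a random tuple $(x,y_1,\dots,y_n)$ satisfies $y_1<\dots<y_n$ and $f(x,y_1)<\dots<f(x,y_n)$ with probability at least $n^{-3n}/2$. Apply Jensen's inequality three times, taking $n$ copies of the row, then $t$ copies of each odd column, and then $t$ copies of each even column. This gives $p_0\geq(n^{-3n}/2)^{nt^2}\geq2^{-n^7}$.

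\begin{claim}\label{claim:step}
If $j\leq n-2$ and $p_j\geq N^{-1/2}$, then $p_{j+1}\geq2^{-O(n^9)}p_j$.
\end{claim}
\begin{proof}
Choose a uniformly random $j$-scheme. Given the blocks and $x_1,\dots,x_j$, the rows $x_{j+1},\dots,x_n$ are independent and uniform on some set $U$. The $j$-schemes with $|U|<2K$, or with a repeated entry in some block, make up at most a $(2K+nt^2)/N\leq p_j/2$ proportion of all tuples. So with probability at least $1/2$, we have $|U|\geq2K$ and no block has a repeated entry.

In that case, at least half of the rows $x\in U$ satisfy the conclusion of Lemma \ref{lem:substitute} with some $U'\subseteq U$ of size at least $|U|/(2K)$. Indeed, otherwise we could apply the lemma to the set of rows which do not.

Let $\mathcal O$ be the event that $x_{j+1}<x_l$ for all $l>j+1$. Call a column $y$ \emph{suitable} if $f(x_{j+1},y)<f(x_l,y)$ for all $l>j+1$. We have shown that, with probability at least $\frac14(2K)^{-n}$, the event $\mathcal O$ holds and every block has a suitable entry. By symmetry within the blocks, the probability that $\mathcal O$ holds and the first entry of every block is suitable is at least
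$$\beta:=\tfrac14(2Kt)^{-n}=2^{-O(n^5)}.$$

Condition on the rows and the even blocks. Let $Q$ be the conditional probability that $\mathcal O$ holds and all first entries are suitable. By the key observation, $Q^t$ is the conditional probability that $\mathcal O$ holds, the first entries of the even blocks are suitable, and \emph{all} entries of the odd blocks are suitable. By Jensen's inequality, this event has probability at least $\beta^t$. Now condition on the rows and the odd blocks, and argue in the same way. With probability at least $\beta^{t^2}=2^{-O(n^9)}$, the event $\mathcal O$ holds and every entry of every block is suitable. This says exactly that our $j$-scheme is a $(j+1)$-scheme.
\end{proof}

Since $C$ is large, Claim \ref{claim:step} and induction give $p_j\geq2^{-O(n^{10})}\geq N^{-1/2}$ for all $j\leq n-1$. In particular $p_{n-1}>0$, a contradiction.
\end{proof}

\section{Concluding remarks}

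Theorem \ref{thm:grid} stops short of a single exponential bound, and it would be interesting to decide whether $R_r(n)\leq2^{n^{O_r(1)}}$. In our proof, the only super-polynomial loss comes from the recursion in Lemma \ref{lem:block}. We have treated $r$ as fixed, and our method says nothing new about the grid Ramsey problem \cite{CFLS}, in which $n=2$ and $r$ grows. For monotone arrays, we do not know the right power of $n$ in $\log M(n)$, which lies between $1$ and $10$.

Both proofs are specific to two dimensions. In dimension $d\geq3$, a new vertex colours $n^{d-1}$ cells, and choosing one substitute for each coordinate value is not enough to correct all of them. Are the multidimensional Ramsey and Erd\H{o}s--Szekeres numbers of \cite{GKS,FG} single exponential in every dimension?

\end{document}
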